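\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\HC}{\mathcal{HC}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bX}{\mathbf X}
\newcommand{\bN}{\mathbf N}
\newcommand{\E}{\mathbb E}
\newcommand{\ot}{\otimes}

\begin{document}

\title[Cyclic cohomology of $C^*$-algebras]{Simplicial and relative cyclic cohomology of $C^*$-algebras and Banach algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a $C^*$-algebra. We prove that $\cH^n(A,A^*)=\{0\}$ for all $n\ge1$, and that the Banach cyclic cohomology group $\HC^n(A)$ is the space of bounded traces on $A$ for even $n$ and is zero for odd $n$. Thus the isomorphism $\HC^n(A)=\HC^n_B(A)$, which Lykova obtained for amenable subalgebras $B$, holds with $B=A$ for every $C^*$-algebra, amenable or not. The vanishing theorem extends to coefficients in the predual of any von Neumann algebra, in any finite von Neumann algebra and in any reflexive bimodule. For general Banach algebras we remove the bounded approximate identity from Lykova's theorem and show that the resulting statement characterizes amenability.
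\end{abstract}

\keywords{Simplicial cohomology, cyclic cohomology, $C^*$-algebra, von Neumann algebra, amenability}

\maketitle

\section*{Introduction}

The Banach cyclic cohomology of an algebra $A$ becomes easier to calculate when the cochains can be assumed to be balanced over a large subalgebra $B$. Following the algebraic work of L.~Kadison [Ka], Z.~A.~Lykova proved that
\[
\HC^n(A)=\HC^n_B(A)\qquad(n\ge0)
\]
whenever $A$ has a bounded approximate identity and $B$ is an amenable closed subalgebra [Ly; Theorem 4.1]. (Equality of cohomology groups will mean topological isomorphism. Results of [Ly] are numbered as in the arXiv version.) She deduced that the cyclic cohomology of a von Neumann algebra is the direct sum of that of its finite type $I$ part and that of its type $II_1$ part [Ly; Corollary 4.5]. The two summands were left uncalculated.

The most one can ask of such a reduction is that it hold with $B=A$, for then only traces remain. Our main result (Theorem \ref{cyclic}) is that this is so for every $C^*$-algebra:
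\[
\HC^n(A)=\HC^n_A(A)=
\begin{cases}A^{tr},& n\text{ even},\\ \{0\},& n\text{ odd},\end{cases}
\]
where $A^{tr}$ is the space of bounded traces. It rests on Theorem \ref{predual}, by which every $C^*$-algebra is simplicially trivial, that is, $\cH^n(A,A^*)=\{0\}$ for all $n\ge1$. In particular we obtain the groups of all von Neumann algebras (Corollary \ref{vn}) and answer the question in [Ly; Remark 1.9].

For $n=1$ the vanishing theorem is due to U.~Haagerup [Ha]. U.~Bader, T.~Gelander and N.~Monod [BGM] extended it to coefficients in preduals of von Neumann algebras. In higher degrees, E.~Christensen and A.~M.~Sinclair [ChS] proved it for nuclear $C^*$-algebras and for $C^*$-algebras without non-zero bounded traces. The cyclic groups of these two classes are calculated in [He] and [ChS]. We know of no earlier result which covers, for example, the second simplicial cohomology group of a free group factor.

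The companion problem of Kadison and Ringrose, whether $\cH^n(\cR,\cR)=\{0\}$ for every von Neumann algebra $\cR$, was recently solved by OpenAI [OA]. That proof uses a random walk on the unitary group, Popa's free independence theorem and a Liouville theorem for maps from $\cR$ to $\cR$. We too use random products of unitaries, but in a different way, and we need neither freeness nor any result of [OA].

In Section 1 we encode a Hochschild cycle in a random unitary $u$ and a random coefficient $\eta$ of mean zero. The value of a cocycle on the cycle becomes, up to a small error, the correlation of $\eta$ with a bounded function of $u$. The key point is that this correlation survives when $u$ is multiplied on both sides by arbitrary unitaries. A product of $k$ independent copies of $u$ is again unitary. So, as with a Riesz product, a single bounded function has the same correlation with each of $k$ martingale differences. In Section 2 we show that this forces the correlation to vanish. That step is modelled on the use of double ergodicity in bounded group cohomology [BuM], [Kai]. In Section 3 we apply the same argument to reflexive bimodules and to finite von Neumann algebras. A special case is a short new proof of the theorem of [OA].

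Section 4 contains the results on cyclic cohomology. There we also give Lykova's theorem its final form for Banach algebras (Theorem \ref{banach}): no hypothesis on $A$ is needed, and the conclusion holds for all $A$ containing $B$ only if $B$ is amenable. One question which we do not settle is stated in Remark \ref{open}.

\setcounter{section}{-1}
\section{Definitions and notation}

Let $A$ be a Banach algebra. We write $A_+$ for the algebra obtained by adjoining an identity $1$, whether or not $A$ has one. If $A$ is a $C^*$-algebra, $A_+$ carries its $C^*$-norm. A Banach $A$-bimodule $X$ is a unital $A_+$-bimodule, and after an equivalent renorming we may and do assume that the actions are contractive.

The space of \emph{$n$-chains} is the projective tensor product
$C_n(A,X)=X\hat\ot A\hat\ot\cdots\hat\ot A$, with $n$ copies of $A$. For $n\ge1$ the \emph{faces} $d_l:C_n(A,X)\to C_{n-1}(A,X)$ are given by
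\begin{align*}
d_l(y_0\ot\dots\ot y_n)&=y_0\ot\dots\ot y_ly_{l+1}\ot\dots\ot y_n\qquad(0\le l<n),\\
d_n(y_0\ot\dots\ot y_n)&=y_ny_0\ot y_1\ot\dots\ot y_{n-1}.
\end{align*}
We put
\[
b=\sum_{l=0}^n(-1)^ld_l,\qquad \Delta(z)=\sum_{l=0}^n\|d_lz\|,
\]
and denote by $Z_n(A,X)$ the space of \emph{cycles}, that is, the kernel of $b$. The space $C^n(A,X^*)$ of bounded $n$-linear maps from $A$ to $X^*$ is the dual of $C_n(A,X)$, and the Hochschild coboundary is $\delta=b^*$. For a Banach bimodule $Y$, the group $\cH^n(A,Y)$ is the space of bounded $n$-cocycles modulo coboundaries of bounded cochains; no closure is taken. The algebra $A$ is \emph{amenable} if $\cH^1(A,X^*)=\{0\}$ for all $X$.

We identify $C^n(A,A^*)$ with the space of bounded $(n+1)$-linear functionals on $A$. Such a functional $f$ is \emph{cyclic} if $\lambda f=f$, where
\[
(\lambda f)(a_0,\dots,a_n)=(-1)^nf(a_1,\dots,a_n,a_0).
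\]
For a closed subalgebra $B$ of $A$, it is \emph{$B$-relative} if
\begin{align*}
f(\dots,a_ls,a_{l+1},\dots)&=f(\dots,a_l,sa_{l+1},\dots)\qquad(0\le l<n),\\
f(a_0,\dots,a_ns)&=f(sa_0,\dots,a_n)
\end{align*}
for all $s\in B$.

\begin{definition}
The cohomology groups of the complex of cyclic cochains are denoted by $\HC^n(A)$, and those of the subcomplex of $B$-relative cyclic cochains by $\HC^n_B(A)$. The map $\HC^n_B(A)\to\HC^n(A)$ induced by the inclusion is called the \emph{natural map}.
\end{definition}

For $\tau\in A^{tr}$ we write $\tau^{(n)}(a_0,\dots,a_n)=\tau(a_0\cdots a_n)$.

A cochain in $C^n(A,Y)$ extends to $A_+$ if we require it to vanish whenever one of its arguments is $1$. A cyclic cochain extends in the same way to a cyclic cochain on $A_+$. In both cases the extension commutes with $\delta$. We call it the \emph{normalized extension}.

In Sections 1--3, $K$ denotes a constant which depends only on the degree $n$ and may change from line to line.

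\section{Hochschild cycles and unitary elements}

In this section $A$ is a unital $C^*$-algebra, $X$ is a unital Banach $A$-bimodule and $n\ge1$. The first lemma is the classical normalization of a simplicial module, with a bound.

\begin{lemma}\label{moore}
Let $z\in Z_n(A,X)$. Then there exists $y\in C_{n+1}(A,X)$ such that $\|y\|\le2^n\|z\|$ and $\Delta(z-by)=0$.
\end{lemma}

\begin{proof}
Let $s_l$ be the operator which inserts the tensor factor $1$ after $y_l$. Suppose that $l<n$ and that $z_l$ is a cycle with $d_jz_l=0$ for $j<l$. We have $d_js_l=s_{l-1}d_j$ for $j<l$, $d_ls_l=d_{l+1}s_l=id$, and $d_js_l=s_ld_{j-1}$ for $j>l+1$. Hence
\[
bs_lz_l=-s_l\sum_{j>l}(-1)^jd_jz_l=(-1)^ls_ld_lz_l .
\]
Put $z_{l+1}=z_l-s_ld_lz_l$. This is a cycle of norm at most $2\|z_l\|$, and $d_jz_{l+1}=0$ for $j\le l$. Starting from $z_0=z$ we reach a cycle $z_n$ which is killed by $d_0,\dots,d_{n-1}$, and hence by $d_n$. Take $y=\sum_{l<n}(-1)^ls_lz_l$.
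\end{proof}

\begin{lemma}\label{gaps}
Let $v_0,\dots,v_n$ be unitaries in $A$, and let $\gamma$ be the isometry of $C_n(A,X)$ given by
\[
\gamma(y_0\ot\dots\ot y_n)=v_ny_0v_0^*\ot v_0y_1v_1^*\ot\dots\ot v_{n-1}y_nv_n^* .
\]
Then, for all $\psi\in C^n(A,X^*)$ and $z\in C_n(A,X)$,
\[
|\psi(\gamma z)-\psi(z)|\le(n+1)\bigl(\|\delta\psi\|\,\|z\|+\|\psi\|\,\Delta(z)\bigr).
\]
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_0\cdots\gamma_n$, where $\gamma_l$ involves only $v_l$. We have $d_l\gamma_lz=d_lz$, and for $j\ne l$ the chain $d_j\gamma_lz$ arises from $d_jz$ by multiplying tensor factors by unitaries. So $\gamma_l$ preserves both the norm and $\Delta$. It is therefore enough to prove the inequality for $\gamma_l$, with constant $1$.

Put $v=v_l$ and define a contraction $s:C_n(A,X)\to C_{n+1}(A,X)$ by
\[
s(y_0\ot\dots\ot y_n)=
\begin{cases}
y_0\ot\dots\ot y_l\ot v^*\ot vy_{l+1}\ot\dots\ot y_n,&l<n,\\
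vy_0\ot y_1\ot\dots\ot y_n\ot v^*,&l=n.
\end{cases}
\]
Then $d_lsz=\gamma_lz$ and $d_{l+1}sz=z$. The other faces of $sz$ arise from the faces $d_jz$, $j\ne l$, by inserting the factor $v^*$ and multiplying one factor by $v$. Thus $\|bsz-(-1)^l(\gamma_lz-z)\|\le\Delta(z)$. Now apply $\psi$.
\end{proof}

We next pass to matrices with rows and columns indexed by $0,\dots,n$, and with matrix units $e_{pq}$. Let $\bA=M_{n+1}(A)$ and $\bX=M_{n+1}(X)$. If $X$ is a von Neumann algebra $N$, on which $A$ acts through a unital $*$-homomorphism, we write $\bX=\bN$ and use the $C^*$-norm. Otherwise we use the norm
\[
\|\xi\|=\sup\{\|(x\xi y)_{pq}\|:\ x,y\in\bA,\ \|x\|,\|y\|\le1,\ 0\le p,q\le n\}.
\]
In either case $\bX$ is a contractive $\bA$-bimodule, and the norm of a matrix lies between $1$ and $(n+1)^2$ times the largest norm of an entry.

Fix $\psi\in C^n(A,X^*)$ and define $\Psi\in C^n(\bA,\bX^*)$ by
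\[
\Psi(\xi\ot x_1\ot\dots\ot x_n)=\sum_{p_0,\dots,p_n}\psi\bigl(\xi_{p_np_0}\ot(x_1)_{p_0p_1}\ot\dots\ot(x_n)_{p_{n-1}p_n}\bigr).
\]
This is composition with the generalized trace, which commutes with the faces [Lo; Section 1.2]. Hence $\|\Psi\|\le K\|\psi\|$ and $\|\delta\Psi\|\le K\|\delta\psi\|$. For a unitary $w\in\bA$ and $\eta\in\bX$, consider the $n$-chain
\[
\Theta(\eta,w)=
\begin{cases}
\eta\ot w\ot w^*\ot\dots\ot w\ot w^*,&n\text{ even},\\
w^*\eta\ot w\ot w^*\ot\dots\ot w^*\ot w,&n\text{ odd}.
\end{cases}
\]
Define $\Phi(w)\in\bX^*$ by $\langle\Phi(w),\eta\rangle=\Psi(\Theta(\eta,w))$. Note that $\|\Phi(w)\|\le\|\Psi\|$ for every $w$.

Fix also a number $0<t\le1$ and a chain
\begin{equation}\label{z}
z=\sum_{i=1}^m\xi_i\ot a_{i1}\ot\dots\ot a_{in},\qquad\|a_{il}\|\le1,\qquad L=\sum_{i=1}^m\|\xi_i\|.
\end{equation}
Put $x_{i0}=\xi_ie_{n0}\in\bX$ and $x_{il}=a_{il}e_{l-1,l}\in\bA$ for $1\le l\le n$. Let
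\[
\Omega=\{1,\dots,m\}\times\{\zeta\in\mathbb C:\zeta^4=1\}^n
\]
carry the uniform probability measure, with expectation $\E$. For a point $\alpha=(i,\zeta_1,\dots,\zeta_n)$ of $\Omega$ set
\[
u_\alpha=\exp\Bigl(t\sum_{l=1}^n(\zeta_lx_{il}-\bar\zeta_lx_{il}^*)\Bigr),\qquad
\eta_\alpha=(-1)^{[n/2]}\,m\,t^{-n}\,\bar\zeta_1\cdots\bar\zeta_n\,x_{i0}.
\]
Each $u_\alpha$ is a unitary in $\bA$, and $\E\eta_\alpha=0$.

In the von Neumann algebra case we shall need a cut-off. Let $c$ be any contraction in $\bN$, and put
\[
\kappa(c)=\max\{\|cx_{il}-x_{il}c\|:1\le i\le m,\ 1\le l\le n\}.
\]
For other modules, read $c=1$ and $\kappa(c)=0$. For a permutation $\pi$ of $\{1,\dots,n\}$ let
\[
z_\pi(c)=\sum_{i=1}^mx_{i0}c\ot x_{i\pi(1)}\ot\dots\ot x_{i\pi(n)},\qquad
\Lambda(c)=\sum_\pi\Psi(z_\pi(c)).
\]
When $c=1$, only the identity permutation contributes to the trace, so
\begin{equation}\label{Lambda}
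\Lambda(1)=\psi(z).
\end{equation}

\begin{proposition}\label{key}
For all unitaries $g,h\in\bA$ and all $c$ as above,
\[
\bigl|\E\langle\Phi(gu_\alpha h),\,g\eta_\alpha cg^*\rangle-\Lambda(c)\bigr|\le\varepsilon+KL\|\psi\|\,\kappa(c),
\]
where
\begin{equation}\label{eps}
\varepsilon=K\bigl(L\|\delta\psi\|+\|\psi\|\,\Delta(z)+tL\|\psi\|\bigr).
\end{equation}
\end{proposition}

\begin{proof}
For $0\le p,q\le n$, the product $x_{ip}x_{iq}$ is zero unless $q\equiv p+1$ modulo $n+1$. In that case it is a matrix unit times the product which occurs in $d_pz$. This has the following consequence.

\smallskip
$(*)$ Consider a sum over $i$ of elementary tensors, all of the same shape, whose factors are words in $x_{i0},\dots,x_{in}$ and $c$, each letter being used once. If some factor contains two adjacent letters $x_{ip}x_{iq}$, then the sum has norm at most $K\Delta(z)$.
\smallskip

\noindent Indeed, the sum is either zero or the image of $d_pz$ under a linear map of norm at most $K$.

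Expand $\E\Theta(\eta_\alpha c,u_\alpha)$ by means of the exponential series. The terms of degree greater than $n$ in the exponent contribute a chain of norm at most $KtL$. A monomial of degree at most $n$ in the $\zeta_l$ and $\bar\zeta_l$ has non-zero mean against $\bar\zeta_1\cdots\bar\zeta_n$ only if it is $\zeta_1\cdots\zeta_n$. So each remaining term contains each of $x_{i1},\dots,x_{in}$ exactly once, and none of their adjoints.

The terms in which each of the last $n$ tensor factors receives exactly one letter add up to $\sum_\pi z_\pi(c)$. (There are $[n/2]$ factors $u_\alpha^*$ among the last $n$, which accounts for the sign in $\eta_\alpha$.) In every other term, either one of these factors receives at least two letters, or the initial factor contains a product $x_{ip}x_{i0}$. Such terms are covered by $(*)$. Hence
\begin{equation}\label{expand}
\Bigl\|\E\Theta(\eta_\alpha c,u_\alpha)-\sum_\pi z_\pi(c)\Bigr\|\le K\bigl(\Delta(z)+tL\bigr).
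\end{equation}

The faces $d_1,\dots,d_n$ of $z_\pi(c)$ are also covered by $(*)$. So is the face $d_0$, after we replace $x_{i0}cx_{i\pi(1)}$ by $x_{i0}x_{i\pi(1)}c$. Therefore
\begin{equation}\label{faces}
\|z_\pi(c)\|\le KL,\qquad\Delta(z_\pi(c))\le K\bigl(\Delta(z)+L\kappa(c)\bigr).
\end{equation}

Now let $\gamma$ be the isometry of Lemma \ref{gaps} for $\bA$ and $\bX$, with $v_l=g$ for even $l$ and $v_l=h^*$ for odd $l$. For either parity of $n$ we have
\[
\Theta(g\eta g^*,guh)=\gamma\,\Theta(\eta,u).
\]
Thus the expectation in the statement is $\Psi(\gamma\,\E\Theta(\eta_\alpha c,u_\alpha))$. By \eqref{expand}, it differs from $\sum_\pi\Psi(\gamma z_\pi(c))$ by at most $K\|\psi\|(\Delta(z)+tL)$. Lemma \ref{gaps} and \eqref{faces} allow us to replace each $\Psi(\gamma z_\pi(c))$ by $\Psi(z_\pi(c))$ within the stated error.
\end{proof}

In Sections 2 and 3 we shall deduce from this that $|\psi(z)|\le\varepsilon$. The next result shows that such an estimate is all we need.

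\begin{proposition}\label{dual}
Suppose that $|\psi(z)|\le\varepsilon$, with $\varepsilon$ as in \eqref{eps}, for all $n\ge1$, all $\psi\in C^n(A,X^*)$, all chains \eqref{z} and all $0<t\le1$. Then, for $n\ge2$, every cocycle $\phi\in C^n(A,X^*)$ has the form $\delta\chi$ with $\|\chi\|\le K\|\phi\|$.
\end{proposition}

\begin{proof}
Let $t\to0$ and take the infimum over all representations \eqref{z}. We obtain
\[
|\psi(z)|\le K\bigl(\|\delta\psi\|\,\|z\|+\|\psi\|\,\Delta(z)\bigr)
\]
for finite sums $z$, and so by continuity for all $z\in C_n(A,X)$. If $z$ is a cycle, apply this to the chain $z-by$ of Lemma \ref{moore}. Since $|\psi(by)|\le\|\delta\psi\|\,\|y\|$, we find that
\[
|\psi(z)|\le K\|\delta\psi\|\,\|z\|\qquad(z\in Z_n(A,X)).
\]
By the Hahn--Banach theorem, this says that the adjoint of $b:C_{n+1}(A,X)\to Z_n(A,X)$ is bounded below. Hence, for every $n\ge1$, each $z\in Z_n(A,X)$ has the form $by$ with $\|y\|\le K\|z\|$.

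Let $\phi$ be a cocycle of degree $n\ge2$. It vanishes on $bC_{n+1}(A,X)=Z_n(A,X)$. So the formula $\chi(by)=\phi(y)$ defines a functional on $bC_n(A,X)=Z_{n-1}(A,X)$, of norm at most $K\|\phi\|$. Any Hahn--Banach extension of $\chi$ satisfies $\delta\chi=\phi$.
\end{proof}

\section{The simplicial cohomology of $C^*$-algebras}

We keep the notation of Section 1. Let $\Omega^{\mathbb Z}$ carry the product measure, and write $\E$ also for the expectation over $\omega=(\omega_j)\in\Omega^{\mathbb Z}$. A function which depends on finitely many coordinates is called a \emph{cylinder function}. Let $\theta$ be the shift, $(\theta\omega)_j=\omega_{j+1}$. For $\bX$-valued functions $y$ and $k\ge1$, put
\begin{gather*}
(Ty)(\omega)=u_{\omega_0}\,y(\theta\omega)\,u_{\omega_0}^*,\qquad
w_k(\omega)=u_{\omega_0}u_{\omega_1}\cdots u_{\omega_{k-1}},\\
\rho_k(y)=\E\langle\Phi(w_k),y\rangle,\qquad
f_k=\frac1k\sum_{j=0}^{k-1}\rho_k\circ T^j .
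\end{gather*}
Then $T^jy=w_j\,(y\circ\theta^j)\,w_j^*$, with $w_0=1$. Since $\theta$ preserves the measure, for $0\le j<k$ we have
\begin{equation}\label{shift}
\rho_k(T^jy)=\E\langle\Phi(gu_{\omega_0}h),\,gyg^*\rangle,
\end{equation}
where $g=u_{\omega_{-j}}\cdots u_{\omega_{-1}}$ and $h=u_{\omega_1}\cdots u_{\omega_{k-1-j}}$ do not depend on $\omega_0$.

Let $\eta$ denote the function $\omega\mapsto\eta_{\omega_0}$. Then $T^j\eta=w_j\eta_{\omega_j}w_j^*$. Since $w_j$ depends only on earlier coordinates and $\E\eta_\alpha=0$,
\begin{equation}\label{mart}
\E\bigl(T^j\eta\mid\omega_i,\ i<j\bigr)=0\qquad(j\ge0).
\end{equation}

\begin{lemma}\label{ergodic}
Let $X=N$ be a von Neumann algebra, on which $A$ acts through a unital $*$-homomorphism, and let $\psi$ take its values in the predual $N_*$. Then $|\psi(z)|\le\varepsilon$.
\end{lemma}

\begin{proof}
Let $\cM=L^\infty(\Omega^{\mathbb Z})\bar\ot\bN$. The operator $T$ is an automorphism of $\cM$. Since $\psi$ takes values in $N_*$, the functionals $\Phi(w)$ and $\Lambda$ on $\bN$ are normal. So $\rho_k$, $f_k$ and $\tilde\Lambda=\E\ot\Lambda$ are normal functionals on $\cM$. We have
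\[
\|f_k\|\le\|\Psi\|,\qquad\|f_k\circ T-f_k\|\le2\|\Psi\|/k .
\]
Let $f\in\cM^*$ be a weak$^*$ cluster point of the sequence $(f_k)$. Then $f\circ T=f$.

The permutations of $\Omega$, acting on the coordinate $\omega_0$, form a finite group $G$ of automorphisms of $\cM$. Let $\mathcal C$ be the convex set of $G$-invariant contractions in $\cM$. For $c\in\mathcal C$ define $\kappa(c)$ as before, regarding the $x_{il}$ as constant functions. We claim that
\begin{equation}\label{fc}
|f(\eta c)-\tilde\Lambda(c)|\le\varepsilon+KL\|\psi\|\,\kappa(c)\qquad(c\in\mathcal C).
\end{equation}
It is enough to prove this with $f_k$ in place of $f$. If we replace $c$ by its conditional expectation given $\omega_{-k},\dots,\omega_k$, then $f_k(\eta c)$ and $\tilde\Lambda(c)$ do not change and $\kappa(c)$ does not increase. So we may assume that $c$ is a cylinder function which does not depend on $\omega_0$. Put $y=\eta c$ in \eqref{shift}, fix all coordinates other than $\omega_0$, and apply Proposition \ref{key}. On averaging over the other coordinates and over $j$ we obtain the claim.

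We now pass to the normal part $f^{\rm n}$ of $f$. There is a central projection $e\in\cM^{**}$ such that the normal part of any $\varphi\in\cM^*$ is $y\mapsto\langle ye,\varphi\rangle$ [Ta; Section III.2]. Automorphisms of $\cM$ preserve $\cM_*$, so their second adjoints fix $e$. In particular $f^{\rm n}\circ T=f^{\rm n}$.

Choose a net $(c_\nu)$ of contractions in $\cM$ which converges weak$^*$ to $e$. After averaging over $G$ we may assume that $c_\nu\in\mathcal C$. Then
\[
f(\eta c_\nu)\to f^{\rm n}(\eta),\qquad\tilde\Lambda(c_\nu)\to\tilde\Lambda(1)=\psi(z),
\]
the second by the normality of $\tilde\Lambda$ and \eqref{Lambda}. Since $e$ is central, the finitely many commutators $c_\nu x_{il}-x_{il}c_\nu$ tend to zero weakly in $\cM$. By Mazur's theorem we can pass to convex combinations so that the two limits are retained and $\kappa(c_\nu)\to0$. Hence \eqref{fc} gives
\[
|f^{\rm n}(\eta)-\psi(z)|\le\varepsilon .
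\]

Finally, the $\bN_*$-valued cylinder functions are norm dense in $\cM_*$. By \eqref{mart}, each of them annihilates $T^j\eta$ for all large $j$. So the bounded sequence $(T^j\eta)$ tends to zero ultraweakly, and $f^{\rm n}(\eta)=\lim_jf^{\rm n}(T^j\eta)=0$.
\end{proof}

\begin{theorem}\label{predual}
Let $A$ be a $C^*$-algebra, let $N$ be a von Neumann algebra, and let $A$ act on $N_*$ through a $*$-homomorphism from $A$ to $N$. Then
\[
\cH^n(A,N_*)=\{0\}
\]
for all $n\ge1$. In particular, $\cH^n(A,A^*)=\{0\}$ for all $n\ge1$. Moreover, every $n$-cocycle $\phi$ is the coboundary of a cochain of norm at most $K\|\phi\|$, where $K$ depends only on $n$.
\end{theorem}

\begin{proof}
We may pass to the normalized extension of $\phi$ to $A_+$, and restrict its primitive to $A$ afterwards. So we may assume that $A$ and the homomorphism are unital.

For $n=1$ we use [BGM; Corollary C]: if the predual of a von Neumann algebra is a contractive Banach bimodule over a unital $C^*$-algebra, then every derivation $D$ into it is implemented by an element of norm at most $\|D\|$.

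For $n\ge2$ we verify the hypothesis of Proposition \ref{dual} for $X=N$. A cochain $\psi$ with values in $N^*$ takes its values in the predual of the von Neumann algebra $N^{**}$. The inclusion $N\subset N^{**}$ induces a contraction on chains which commutes with the faces. So Lemma \ref{ergodic}, applied to $N^{**}$, gives $|\psi(z)|\le\varepsilon$ for every chain \eqref{z} with coefficients in $N$.

Hence a cocycle $\phi\in C^n(A,N_*)$ has the form $\delta\chi$ with $\chi\in C^{n-1}(A,N^*)$ and $\|\chi\|\le K\|\phi\|$. The projection of $N^*$ onto its normal part $N_*$ is a contractive bimodule map. On composing it with $\chi$ we obtain the required primitive. For the assertion about $A^*$, take $N=A^{**}$.
\end{proof}

\begin{corollary}
Let $A$ be a $C^*$-algebra. Then the Banach simplicial homology groups $\cH_n(A,A)=Z_n(A,A)/bC_{n+1}(A,A)$ are zero for all $n\ge1$.
\end{corollary}

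\begin{proof}
Since $\cH^{n+1}(A,A^*)=\{0\}$, the closed range theorem shows that $bC_{n+1}(A,A)$ is closed. Since $\cH^n(A,A^*)=\{0\}$, every functional which annihilates this subspace also annihilates $Z_n(A,A)$.
\end{proof}

\section{Reflexive and finite coefficient modules}

For some modules the averages of the functions $T^j\eta$ tend to zero in norm, and no cut-off is needed. We state the result for $n\ge2$. The case $n=1$ is a classical application of the Ryll-Nardzewski fixed point theorem.

\begin{theorem}\label{other}
Let $A$ be a $C^*$-algebra, and let $Y$ be either
\begin{itemize}
\item[(i)] a reflexive Banach $A$-bimodule, or
\item[(ii)] a finite von Neumann algebra, on which $A$ acts through a $*$-homomorphism.
\end{itemize}
Then $\cH^n(A,Y)=\{0\}$ for all $n\ge2$.
\end{theorem}

\begin{proof}
As before, we may assume that $A$ and $Y$ are unital. Write $Y=X^*$, where $X=Y^*$ in case (i) and $X=Y_*$ in case (ii). Let $\psi$, $z$ and $t$ be as in Section 1. By \eqref{shift}, \eqref{Lambda} and Proposition \ref{key} with $c=1$,
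\[
|\rho_k(\sigma_k)-\psi(z)|\le\varepsilon,\qquad\text{where }\sigma_k=\frac1k\sum_{j=0}^{k-1}T^j\eta .
\]
Since $|\rho_k(\sigma_k)|\le\|\Psi\|\,\E\|\sigma_k\|$, by Proposition \ref{dual} it is enough to prove that $\E\|\sigma_k\|\to0$.

(i) The Bochner space $L^2(\Omega^{\mathbb Z},\bX)$ is reflexive [DU; Chapter IV], and $T$ is an isometry of it. By the mean ergodic theorem, $\sigma_k$ converges in norm to some $\sigma$. By \eqref{mart}, $\E(\sigma\mid\omega_i,\ i<j)=0$ for every $j$. Hence $\sigma=0$.

(ii) Identify $\bX$, up to an equivalent norm, with the predual of the finite von Neumann algebra $M_{n+1}(Y)$. There is a normal tracial state $\tau$ on this algebra such that each of $x_{10},\dots,x_{m0}$ is a norm limit of functionals $\tau(y\,\cdot)$ with $y\in M_{n+1}(Y)$. If the $x_{i0}$ in the definition of $\eta$ are changed slightly, then $\E\|\sigma_k\|$ changes slightly, uniformly in $k$. So we may assume that they have this form. Then the functions $T^j\eta$ form a bounded sequence in $L^2(\Omega^{\mathbb Z},L^2(\tau))$, and they are orthogonal by \eqref{mart}. Thus $\E\|\sigma_k\|=O(k^{-1/2})$.
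\end{proof}

Part (i) applies to all Hilbert bimodules, and to non-commutative $L^p$-spaces with $1<p<\infty$. For $A=Y$, part (ii) is the finite case of the theorem of [OA]. The properly infinite case was already known [CES], so this gives a second proof of that theorem.

\section{Relative cyclic cohomology}

\begin{theorem}\label{cyclic}
Let $A$ be a $C^*$-algebra. Then
\begin{itemize}
\item[(i)] for even $n\ge0$ the map $\tau\mapsto[\tau^{(n)}]$ is a topological isomorphism of $A^{tr}$ onto $\HC^n(A)$, and for odd $n$ we have $\HC^n(A)=\{0\}$;
\item[(ii)] the natural map $\HC^n_A(A)\to\HC^n(A)$ is a topological isomorphism for all $n\ge0$;
\item[(iii)] for every closed subalgebra $B$ of $A$ and all $n\ge0$, the natural map $\HC^n_B(A)\to\HC^n(A)$ has a continuous linear right inverse.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Since $A$ has a bounded approximate identity, we have the Connes--Tsygan exact sequence
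\[
\cH^n(A,A^*)\longrightarrow\HC^{n-1}(A)\overset{S}{\longrightarrow}\HC^{n+1}(A)\longrightarrow\cH^{n+1}(A,A^*)
\]
for $n\ge0$, where $\HC^{-1}(A)=\{0\}$; see [He] or [Ly; Proposition 3.5]. By Theorem \ref{predual}, $\HC^1(A)=\{0\}$ and $S$ is bijective for all $n\ge1$. Also $\HC^0(A)=A^{tr}$.

The map $S$ is the composition of two connecting maps. Let $\delta'$ denote $\delta$ without its last term. If $f=(1+\lambda+\dots+\lambda^n)f_1$ is a cyclic $n$-cocycle and $\delta'f_1=(1-\lambda)f_2$, then $S[f]=\pm[\delta f_2]$. For even $n$ and $\tau\in A^{tr}$ we have
\[
\lambda\tau^{(n)}=\tau^{(n)},\qquad
\delta'\tau^{(n)}=\tau^{(n+1)}=\tfrac12(1-\lambda)\tau^{(n+1)},\qquad
\delta\tau^{(n+1)}=\tau^{(n+2)}.
\]
Hence $S[\tau^{(n)}]=\pm[\tau^{(n+2)}]/(2n+2)$. By induction, $\tau\mapsto[\tau^{(n)}]$ is a continuous bijection. Its inverse is continuous by the open mapping theorem, applied to the surjection $(\tau,\chi)\mapsto\tau^{(n)}+\delta\chi$ onto the space of cyclic $n$-cocycles.

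(ii) Let $f$ be an $A$-relative $n$-cochain, and let $(e_\nu)$ be a contractive approximate identity of $A$. We have $f(a_0,\dots,a_n)=\lim_\nu f(a_0,a_1e_\nu,\dots,a_ne_\nu)$. Move the elements $a_l$ to the left in turn, using $\|e_\nu a_l-a_le_\nu\|\to0$. This gives
\[
f(a_0,\dots,a_n)=\lim_\nu f(a_0\cdots a_n,e_\nu,\dots,e_\nu).
\]
Thus $f(a_0,\dots,a_n)=\tau(a_0\cdots a_n)$, where $\tau$ is a weak$^*$ cluster point of the functionals $f(\,\cdot\,,e_\nu,\dots,e_\nu)$. The identity $f(sa_0,\dots,a_n)=f(a_0,\dots,a_ns)$ shows that $\tau$ is a trace. Now $\|\tau^{(n)}\|=\|\tau\|$ and $\lambda\tau^{(n)}=(-1)^n\tau^{(n)}$. So the complex of $A$-relative cyclic cochains is $A^{tr}$ in even degrees and zero in odd degrees, and (ii) follows from (i).

(iii) The isomorphism in (ii) factors through $\HC^n_B(A)$.
\end{proof}

\begin{corollary}\label{vn}
Let $\cR$ be a von Neumann algebra, and let $Z$ be the centre of its largest finite direct summand. Then $\cH^n(\cR,\cR^*)=\{0\}$ for all $n\ge1$, and
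\[
\HC^{2k}(\cR)=Z^*,\qquad\HC^{2k+1}(\cR)=\{0\}
\]
for all $k\ge0$. In particular, a factor of type $II_1$ has the same cyclic cohomology as $\mathbb C$.
\end{corollary}

\begin{proof}
A bounded trace vanishes on the properly infinite summand. On the finite summand it factors through the centre-valued trace, by the Dixmier approximation theorem. So $\cR^{tr}=Z^*$, and Theorems \ref{predual} and \ref{cyclic} apply.
\end{proof}

We return to general Banach algebras. We use the unital case of [Ly; Theorem 4.1] in the form in which it is proved there: if $B$ is an amenable closed subalgebra of a unital Banach algebra, then the natural map is an isomorphism in every degree.

\begin{theorem}\label{banach}
For a Banach algebra $B$ the following are equivalent:
\begin{itemize}
\item[(i)] $B$ is amenable;
\item[(ii)] for every Banach algebra $A$ which contains $B$ as a closed subalgebra, the natural map $\HC^n_B(A)\to\HC^n(A)$ is a topological isomorphism for all $n\ge0$;
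\item[(iii)] for every unital Banach algebra $A$ which contains $B$ as a closed subalgebra, the natural map $\HC^1_B(A)\to\HC^1(A)$ is surjective.
\end{itemize}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii). The algebra $B_+$ is amenable. By [Jo] there is a bounded net $m_\nu=\sum_kp_k\ot q_k$ in $B_+\hat\ot B_+$ such that $\|sm_\nu-m_\nu s\|\to0$ for all $s\in B$, and $\sum_kp_kq_k\to1$. (We suppress the dependence of $p_k$ and $q_k$ on $\nu$.) On adding $(1-\sum_kp_kq_k)\ot1$ to $m_\nu$, we may assume that $\sum_kp_kq_k=1$. For $f\in C^n(A,A^*)$ put
\[
(P_\nu f)(a_0,\dots,a_n)=\sum_{k_0,\dots,k_n}f(q_{k_n}a_0p_{k_0},\,q_{k_0}a_1p_{k_1},\dots,q_{k_{n-1}}a_np_{k_n}).
\]
In each degree the operators $P_\nu$ are uniformly bounded and commute with $\lambda$. Since $\sum_kp_kq_k=1$, they commute with $\delta$ and fix the $B$-relative cochains.

Let $Pf$ be the pointwise limit of $P_\nu f$ along a fixed ultrafilter which refines the order filter. Then $P$ has the same properties. Moreover, $Pf$ is $B$-relative, because $\|sm_\nu-m_\nu s\|\to0$. So $P$ induces a continuous left inverse of the natural map.

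It remains to prove that the natural map is surjective. Let $f$ be a cyclic cocycle on $A$. By Lykova's theorem for $A_+$, its normalized extension has the form $f'+\delta\chi$, where $\chi$ is a cyclic cochain and $f'$ is a $B$-relative cyclic cocycle on $A_+$. Restriction to $A$ shows that $[f]$ lies in the image.

(ii)$\Rightarrow$(iii) is obvious.

(iii)$\Rightarrow$(i). Let $X$ be a Banach $B$-bimodule and let $D:B\to X^*$ be a bounded derivation. Put $D1=0$. Let $A=B_+\oplus X$, with the $\ell^1$-norm and the product $(s+\xi)(s'+\xi')=ss'+s\xi'+\xi s'$. The derivation identity shows that
\[
f(s+\xi,s'+\xi')=\langle Ds',\xi\rangle-\langle Ds,\xi'\rangle
\]
is a cyclic $1$-cocycle on $A$. By (iii), $f=f'+\delta\chi$, where $\chi\in A^*$ and $f'$ is a $B$-relative cocycle. For $a\in A$ we have $f'(a,1)=\delta f'(a,1,1)=0$. So $f'(\xi,s)=f'(\xi s,1)=0$ for $\xi\in X$ and $s\in B$. Therefore $\langle Ds,\xi\rangle=\chi(\xi s-s\xi)$, and $D$ is inner.
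\end{proof}

\begin{remark}\label{open}
Let $B$ be a $C^*$-subalgebra of a $C^*$-algebra $A$. The natural map $\HC^n_B(A)\to\HC^n(A)$ is always surjective, and it is injective if $B$ is amenable or $B=A$. We have not decided whether it is injective for every $B$ in every degree. The algebras $B_+\oplus X$ used above are not $C^*$-algebras, so they do not bear on this question.
\end{remark}

\begin{thebibliography}{BGM}

\bibitem[BGM]{BGM} U. Bader, T. Gelander and N. Monod, \emph{A fixed point theorem for $L^1$ spaces}, Invent. Math. \textbf{189} (2012), 143--148; arXiv:1012.1488.

\bibitem[BuM]{BuM} M. Burger and N. Monod, \emph{Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. \textbf{12} (2002), 219--280.

\bibitem[CES]{CES} E. Christensen, E. G. Effros and A. M. Sinclair, \emph{Completely bounded multilinear maps and $C^*$-algebraic cohomology}, Invent. Math. \textbf{90} (1987), 279--296.

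\bibitem[ChS]{ChS} E. Christensen and A. M. Sinclair, \emph{On the vanishing of $H^n(\mathcal A,\mathcal A^*)$ for certain $C^*$-algebras}, Pacific J. Math. \textbf{137} (1989), 55--63.

\bibitem[DU]{DU} J. Diestel and J. J. Uhl, \emph{Vector measures}, Math. Surveys 15, Amer. Math. Soc., 1977.

\bibitem[Ha]{Ha} U. Haagerup, \emph{All nuclear $C^*$-algebras are amenable}, Invent. Math. \textbf{74} (1983), 305--319.

\bibitem[He]{He} A. Ya. Helemskii, \emph{Banach cyclic (co)homology and the Connes--Tzygan exact sequence}, J. London Math. Soc. (2) \textbf{46} (1992), 449--462.

\bibitem[Jo]{Jo} B. E. Johnson, \emph{Approximate diagonals and cohomology of certain annihilator Banach algebras}, Amer. J. Math. \textbf{94} (1972), 685--698.

\bibitem[Ka]{Ka} L. Kadison, \emph{A relative cyclic cohomology theory useful for computations}, C. R. Acad. Sci. Paris S\'er. I \textbf{308} (1989), 569--573.

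\bibitem[Kai]{Kai} V. A. Kaimanovich, \emph{Double ergodicity of the Poisson boundary and applications to bounded cohomology}, Geom. Funct. Anal. \textbf{13} (2003), 852--861.

\bibitem[Lo]{Lo} J.-L. Loday, \emph{Cyclic homology}, Springer, 1992.

\bibitem[Ly]{Ly} Z. A. Lykova, \emph{Relative cohomology of Banach algebras}, J. Operator Theory \textbf{41} (1999), 23--53; arXiv:math/9512210.

\bibitem[OA]{OA} OpenAI, \emph{Vanishing of higher bounded Hochschild cohomology}, preprint, 23 September 2026, github.com/openai/math.

\bibitem[Ta]{Ta} M. Takesaki, \emph{Theory of operator algebras I}, Springer, 1979.

\end{thebibliography}

\end{document}
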